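\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bX}{\overline X}

\title{A stochastic Fisher-KPP equation in two dimensions as the limit of the spatial $\Lambda$-Fleming-Viot process with selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a population living in the plane, modelled by the spatial $\Lambda$-Fleming-Viot process, in which one allele is favoured by selection and lost through mutation. We let the impact of reproduction events tend to zero while the two forces nearly balance. The rescaled frequency of the allele converges to a measure-valued Markov process which solves
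\[
\partial_tX=\tfrac12\Delta X+\theta X-{:}X^2{:}+\sqrt{2X}\,\dot W\qquad\text{on }\R^2,
\]
where the square is defined by subtracting a logarithmically divergent multiple of $X$. Migration, competition and genetic drift are all of order one in this limit. The equation is the field theory of directed percolation in $2+1$ dimensions. We show that the limit is self-dual and has a phase transition between extinction and survival. We also locate the largest mutation rate which the allele can withstand, up to an error of the order of the impact parameter.
\end{abstract}

\section*{Introduction}

Suppose that an advantageous allele is spreading through a spatially distributed population, and that recurrent mutation turns it back into the other type. Can it maintain itself? At infinite population density one only has to compare the strength of selection with the mutation rate. At finite density, genetic drift gathers the copies of the allele into clusters, inside which they compete with one another. The allele may then disappear even though it is favoured on average.

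In a linear habitat, the standard description of a rare allele under these forces is the Fisher-KPP equation with branching noise,
\begin{equation}\label{spde1}
\partial_tX=\tfrac12\Delta X+\theta X-X^2+\sqrt{2X}\,\dot W, \tag{1}
\end{equation}
where $\dot W$ is space-time white noise. C.~Mueller and R.~Tribe obtained \eqref{spde1} from the long range contact process \cite{MT95}, and proved that it has a phase transition in $\theta$ \cite{MT94}. The one-dimensional theory of this equation and of its Wright-Fisher counterpart is by now extensive; see \cite{BMS24,KT26,EFHP26} for recent work.

Most populations occupy two dimensions, and there \eqref{spde1} has no evident meaning. Without the term $X^2$ its solution is super-Brownian motion, which in the plane is a singular measure and cannot be squared. The lack of a continuum equation is one of the reasons for studying the spatial $\Lambda$-Fleming-Viot process (SLFV), introduced in \cite{Eth08,BEV10}. In this model reproduction happens at the points of a Poisson process, and each event replaces a fraction $u$ of the population inside a ball. The small-$u$ limits of the SLFV with selection which are known in the plane each leave out one of the terms of \eqref{spde1}. In \cite{EVY20} the limit is a stochastic equation in dimension one, but it is deterministic in dimension two. R.~Forien and S.~Penington \cite{FP17} recovered genetic drift as a small Gaussian correction, which solves a linear equation. For a rare allele, \cite{CE18} obtained super-Brownian motion (see also \cite{CP20}), so that the competition is lost.

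The same obstacle appears for the contact process. R.~Durrett and E.~Perkins \cite{DP99}, sharpening \cite{BDS89}, showed that in dimensions two and higher the long range contact process converges to super-Brownian motion with a drift. The only trace of the competition is this drift, which comes from collisions between close relatives. Singular interactions have been constructed between two different super-Brownian populations \cite{EP94,Myt99}, and between a population and its own past \cite{LPZ14}. We know of no earlier construction of a planar super-Brownian motion which competes with its own present state at zero range. In physics, such an object is the starting point of the theory of directed percolation, under the name of Reggeon field theory \cite{CS80,Jan81}. It is also expected to govern the balance between selection and mutation in spatial populations \cite{LKN13}.

In this paper we construct this process and show that it is a scaling limit of the SLFV. It solves \eqref{spde1} on $\R^2$ with $X^2$ replaced by
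\begin{equation}\label{wick}
{:}X^2{:}\;=\;\lim_{\eta\to0}\Big((P_\eta X)^2-\frac1{2\pi}\log\frac1\eta\;X\Big), \tag{2}
\end{equation}
where $P_\eta$ is the heat semigroup. The subtracted term is the competition between close relatives found in \cite{DP99}. We compensate for it and look at a time scale which is longer by a logarithmic factor, on which the remaining competition is of order one. Subtractions like \eqref{wick} are familiar from the self-intersections of free super-Brownian motion \cite{Ros92} and from the dynamical $\Phi^4_2$ model \cite{MW17}.

As an application we study the \emph{error threshold}, that is, the mutation rate above which the advantageous allele is lost. For selection strength $s$ it equals $s/(1+s)$ at infinite density. We show that genetic drift lowers it by an explicit multiple of $u\log(1/u)$, with an error $O(u)$.

The proof does not work with the limiting equation directly. Equation \eqref{spde1} is formally self-dual (see \cite{HT04} for dimension one). We show that two copies of the SLFV whose rescaled interaction ranges are both of order $\e$ are dual to each other up to a power of $\e$. The use of an approximate duality goes back to L.~Mytnik \cite{Myt98,Myt99}. Because we only compare neighbouring scales, moment bounds which lose powers of $\log(1/\e)$ suffice, somewhat as in Nelson's treatment of $\Phi^4_2$ \cite{Nel66}. The errors are summable along dyadic scales, so the laws form a Cauchy sequence. Every estimate which is uniform in $\e$ is then obtained by proving it at one convenient scale and transferring it to all smaller ones.

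Section~\ref{s:model} defines the model and Section~\ref{s:results} states the results. In Section~\ref{s:mp} we write down the martingale problem, bound the moments and state the comparison between scales. This comparison is proved in Section~\ref{s:dual}. The scaling limit is constructed in Section~\ref{s:limit}, and the phase transition is the subject of Section~\ref{s:phase}. The appendix contains a kernel estimate.

\section{Definition of the model}\label{s:model}

\subsection{The SLFV with selection and mutation}

There are two alleles, and $q_t(x)\in[0,1]$ is the frequency of the advantageous one at $x\in\R^2$. The parameters are the impact $u\in(0,1)$, the selection strength $s\in(0,1]$ and the mutation probability $\mu\in[0,1]$.

At each event a parent is sampled from a disc. With probability $s$ a second one is sampled, and the advantageous type prevails if either of them carries it. With probability $\mu$ the offspring then mutate to the other type. If the mean frequency in the disc is $w$, the offspring are therefore advantageous with probability
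\[
(1-\mu)\big(w+sw(1-w)\big)=\beta(w-bw^2),\qquad \beta=(1-\mu)(1+s),\quad b=\frac s{1+s}.
\]

\begin{definition}\label{d:slfv}
Let $\Pi$ be a Poisson point process on $\R_+\times\R^2\times[0,1]$ with Lebesgue intensity. At $(t,z,U)\in\Pi$, let $w$ be the average of $q_{t^-}$ over the disc $B(z,1)$ and put $k=\mathbf 1_{U<\beta(w-bw^2)}$. Then
\[
q_t=q_{t^-}+u\,\mathbf 1_{B(z,1)}\,(k-q_{t^-}).
\]
\end{definition}

This is a case of the haploid model with frequency dependent selection of \cite{FP17}. The value $q_t(x)$ depends on finitely many events, since the backward exploration of the relevant discs is dominated by a branching process. The definition thus makes sense pathwise for every Borel $q_0$.

In the proofs we also let $\beta=\beta(z)\in[0,1+s]$ depend on the centre of the event. Since $w-bw^2$ is increasing on $[0,1]$, the process built from a given $\Pi$ is increasing in $q_0$ and in $\beta$.

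\subsection{The dual process}

For constant $\beta$, let $\xi_t$ be the following finite system of lineages. At an event, each lineage in the disc is marked independently with probability $u$. If there is at least one mark, the marked lineages are replaced by $\nu$ independent uniform points of the disc. Here $\nu$ equals $0$, $1$ or $2$ with probabilities $\mu$, $(1-\mu)(1-s)$ and $(1-\mu)s$, so that $\E\nu=\beta$. Expanding the product over one event gives the usual duality (compare \cite{EVY20}),
\begin{equation}\label{momdual}
\E\prod_{x\in\xi_0}(1-q_t(x))=\E\prod_{x\in\xi_t}(1-q_0(x)).
\end{equation}
We shall need it only in Subsection~\ref{s:ext}.

\section{Statement of the results}\label{s:results}

\subsection{The scaling limit}

Fix $s$ and set
\begin{equation}\label{scaling}
\e^2=2\pi b\,u,\qquad A=\frac1{\pi u}=\frac{2b}{\e^2},\qquad X^\e_t(x)=A\,q_{2A\e^{-2}t}(x/\e).
\end{equation}
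Given $\theta\in\R$, choose the mutation probability so that
\begin{equation}\label{thetaeps}
\beta=1+\frac{\e^2}2\theta_\e,\qquad \theta_\e=\theta+\frac1{2\pi}\log\frac1{\e^2}+c_0 .
\end{equation}
The numerical constant $c_0$ is defined in \eqref{c0} and only fixes the origin of $\theta$.

Let $P_\eta$ denote both the semigroup generated by $\frac12\Delta$ and its kernel. Let $\cD$ be the set of non-negative, compactly supported Lipschitz functions on $\R^2$, and let $M_F$ be the space of finite measures on $\R^2$ with the weak topology. We identify a function with the measure which has it as density, and write $X(\phi)=\ip X\phi$.

\begin{thm}[The stochastic Fisher-KPP equation in the plane]\label{t:main}
Let $\theta\in\R$ and $X_0^\e=f\in\cD$. As $u\to0$, $X^\e$ converges in distribution in $D([0,\infty),M_F)$ to a continuous process $X$, whose law depends only on $\theta$ and $f$. It has the following properties.

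(i) For $\phi\in C_c^\infty(\R^2)$ and $t\ge0$,
\[
N^\eta_t(\phi)=\int_0^t\Big\langle (P_\eta X_r)^2-\frac1{2\pi}\log\frac1\eta\,X_r,\ \phi\Big\rangle\,dr
\]
converges in $L^2$ as $\eta\to0$. The limit $N_t(\phi)$ has a continuous version, and
\begin{equation}\label{limitmp}
M_t(\phi)=X_t(\phi)-\ip f\phi-\int_0^tX_r\big(\tfrac12\Delta\phi+\theta\phi\big)\,dr+N_t(\phi)
\end{equation}
is a continuous martingale with quadratic variation $2\int_0^tX_r(\phi^2)\,dr$.

(ii) $X$ is a Markov process. It is self-dual: if $Y$ is the limit started from $g\in\cD$, with the same $\theta$, then
\[
\E\, e^{-\ip{X_t}g}=\E\, e^{-\ip f{Y_t}}.
\]
\end{thm}

The proof gives a rate. The Laplace functionals of the finite dimensional distributions, with test functions in $\cD$, converge with error $O(\e^{1/8}\log^C(1/\e))$.

\subsection{The phase transition and the error threshold}

\begin{thm}[Phase transition]\label{t:phase}
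There is $\theta_c\in(-\infty,\infty)$ with the following property. If $\theta<\theta_c$, then $X_t(1)\to0$ in probability as $t\to\infty$, for every $f\in\cD$. If $\theta>\theta_c$, this fails for some $f\in\cD$.

Moreover, for all sufficiently negative $\theta$, $\E X_t(1)$ decays exponentially. For all sufficiently large $\theta$ there is $f\in\cD$ such that $\limsup_{t\to\infty} X_t(1)>0$ with probability at least $1/2$.
\end{thm}

Start the SLFV from $q_0\equiv1$. By monotonicity, $\E q_t(0)$ decreases in $t$ and in $\mu$. The error threshold is
\[
\mu_c(u,s)=\sup\big\{\mu:\ \lim_{t\to\infty}\E q_t(0)>0\big\}.
\]

\begin{thm}[Error threshold]\label{t:threshold}
For fixed $s\in(0,1]$, as $u\to0$,
\[
\mu_c(u,s)=\frac s{1+s}-\frac{s}{2(1+s)^2}\,u\log\frac1u+O(u).
\]
\end{thm}

\begin{remark}
The process $X$ is singled out as the limit of the whole family $X^\e$. We do not prove that every solution of the martingale problem \eqref{limitmp} has this law. Nor do we identify the coefficient of $u$ in Theorem~\ref{t:threshold}, which we expect to be determined by $\theta_c$.
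\end{remark}

\section{The martingale problem for the rescaled process}\label{s:mp}

\subsection{The martingale problem}

We call $\e$ the \emph{cutoff}, and always assume it to be small. We need a slightly larger class of processes than the one in Theorem~\ref{t:main}. Given a \emph{potential} $V\geq0$, put
\[
\kappa=\theta_\e-V,\qquad\beta=(1+\e^2\kappa/2)_+ .
\]
We also allow \emph{immigration}: at finitely many deterministic times, $X$ is replaced by $X+g(1-X/A)$ for some $g\in\cD$.

\begin{definition}
Let $\log(1/\e)\le\Lambda\le\e^{-1/2}$. The data of the process are \emph{$\Lambda$-admissible} if the following hold.
\begin{itemize}
\item $|\theta|\le\Lambda$.
\item The potential and the immigration functions are bounded by $\Lambda$ and $\Lambda$-Lipschitz.
\item The initial state $f$ is a Borel function with $0\le f\le\Lambda$.
\item $f$ and the immigration functions vanish outside $B(0,\Lambda)$.
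\end{itemize}
\end{definition}

Nothing below changes if $\Lambda$ is multiplied by a constant. For admissible data, $\beta=1+\e^2\kappa/2\geq1/2$.

Fix a time horizon $T$. We write $\zeta=\cO(a)$ if, for every $p<\infty$,
\[
\E[|\zeta|^p]^{1/p}\le C\Lambda^Ca .
\]
Here $C$ may depend on $p$, $s$, $T$ and the number of times involved, but not on $\e$, $\Lambda$ or the data. For a random field the bound is uniform in space and time. The notation $\|\cdot\|_p$ is reserved for norms on $\R^2$.

Let $K$ be the uniform probability density on $B(0,\e)$ and let $\bX=K*X$. In the variables \eqref{scaling}, events occur at rate $2A\e^{-4}\,dt\,dz$. An event centred at $z$ produces the jump
\[
\e^2K(\cdot-z)\,(k-X/A),\qquad\text{where }\ \mathbb P(k=1)=\frac{\beta(z)}A\Big(\bX(z)-\frac bA\bX(z)^2\Big).
\]
Let $\cL\phi=2\e^{-2}(K*K*\phi-\phi)$ and $T_r=e^{r\cL}$. For smooth $\phi$, $\cL\phi=\frac12\Delta\phi+O(\e^2)$, with an error controlled by the fourth derivatives of $\phi$.

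Since $A=2b\e^{-2}$, for every finite signed measure $\phi$ and between immigration times,
\begin{equation}\label{mp}
dX_t(\phi)=\ip{\cL X_t+R_t}\phi\,dt+d\mathcal M_t(\phi),\qquad R=K*(\kappa\bX-\beta\bX^2).
\end{equation}
The martingale $\mathcal M(\phi)$ has predictable variation $\int_0^t\Gamma_r(\phi)\,dr$, with
\begin{equation}\label{Gamma}
\Gamma(\phi)=2A\int\E_k\Big[\big(K*((k-X/A)\phi)\big)(z)^2\Big]dz ,
\end{equation}
where $\E_k$ averages over the type $k$ at an event centred at $z$. As $0\le X\le A$,
\begin{equation}\label{Gammabound}
\Gamma(\phi)\le C\ip{\bX}{(K*|\phi|)^2}+C\ip{X|\phi|}{K*K*|\phi|}.
\end{equation}
The jumps of $\mathcal M(\phi)$ are at most $\e^2\|K*|\phi|\|_\infty$. This is bounded by the total variation of $\phi$, and by $C\e\|\phi\|_2$. We repeatedly use Burkholder's inequality, which bounds the $L^p$ norm of the supremum of a martingale by those of the square root of its predictable variation and of its largest jump.

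\subsection{Moment estimates}

\begin{lemma}\label{l:moments}
For $\Lambda$-admissible data and $t\le T$, we have $X_t(x)=\cO(1)$ and $\E X_t(x)\le e^{C\Lambda-|x|}$. Consequently $\|X_t\|_1+\|X_t\|_2=\cO(1)$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the probability density proportional to $\exp(-\frac12\sqrt{1+|x|^2})$, and let $U^x_t=\ip{X_t}{\varrho(\cdot-x)}$. We have $|\cL\varrho|\le C\varrho$, and $K*\varrho$ is comparable to $\varrho$. By Jensen's inequality the drift of $U=U^x$ is at most $C\Lambda U-cU^2$. Its variation grows at rate at most $CU$ and its jumps are bounded. For $p\ge2$ it follows that
\[
\frac d{dt}\E U^p\le C\Lambda\,\E U^p-c\,\E U^{p+1}+C\,\E U^{p-1}+C.
\]
Each immigration adds at most $\Lambda$. Hence $U^x_t=\cO(1)$.

Next, $R\le\kappa_+K*K*X$ with $\kappa_+=C\Lambda$. The operator $\cL+\kappa_+K*K*{}$ generates the positive semigroup $T^+_r=e^{\kappa_+r}T_{r(1+\e^2\kappa_+/2)}$. With $h=t\wedge\Lambda^{-1}$, the mild form of \eqref{mp} gives
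\[
X_t(x)\le T_h^+X_{t-h}(x)+C\Lambda+\text{a stochastic integral over }[t-h,t].
\]
If $h=t$, the first term is at most $C\Lambda$. Otherwise it is at most $C\Lambda U^x_{t-h}+1$, by \eqref{tr} and $X\le A$.

Let $m_p=\sup_{t\le T,\,x}\E[X_t(x)^p]^{1/p}$, which is at most $A$. By \eqref{Gammabound} and Lemma~\ref{l:kernel}, the variation of the stochastic integral has $L^p$ norm at most
\[
Cm_p\int_0^h\frac{dr}{r+\e^2}\le C\Lambda m_p ,
\]
and its jumps are bounded. Thus $m_p\le C\Lambda^C+C(\Lambda m_p)^{1/2}$, which proves the first claim.

For a unit vector $e$ we have $T_t^+e^{-e\cdot x}\le e^{C\Lambda}e^{-e\cdot x}$. The initial state and the immigration functions are at most $\Lambda e^{\Lambda-e\cdot x}$. Taking expectations in the mild form and choosing $e=x/|x|$ gives the second claim. The last one follows by H\"older's inequality.
\end{proof}

It follows that $R=\cO(1)$ and, from \eqref{Gamma}, that for deterministic $\phi$,
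\begin{equation}\label{Gammaapprox}
\Gamma(\phi)=2\ip{\bX}{(K*\phi)^2}+\cO\big(\e^2\|K*|\phi|\|_2^2\big).
\end{equation}
If there is no immigration in $(t-\tau,t]$, then
\begin{equation}\label{mild}
X_t(\phi)=X_{t-\tau}(T_\tau\phi)+\cO(\tau\|\phi\|_1)+\mathcal M ,
\end{equation}
where $\mathcal M$ is the increment over $[t-\tau,t]$ of a martingale, with variation $\int_0^\tau\Gamma_{t-r}(T_r\phi)\,dr$. In particular, for $\e^2\le\tau\le1$,
\begin{equation}\label{freeze}
X_t(\phi)=X_{t-\tau}(T_\tau\phi)+\cO\big(\sqrt\tau\,(\|\phi\|_1+\|\phi\|_2)\big).
\end{equation}

\subsection{Comparison between scales}

A \emph{test functional of degree $k$ and size $\Lambda$} is a functional of the form
\[
\Phi(X)=\prod_{i=1}^kX_{t_i}(\phi_i)\ \exp\Big(-\sum_{j=1}^lX_{t_j'}(g_j)\Big).
\]
All times lie in $(0,T]$, the functions $\phi_i$ and $g_j$ are bounded by $\Lambda$ and $\Lambda$-Lipschitz, and $g_j\ge0$. Put $\gamma_k=1/(8k+8)$. All our theorems rest on the following result, proved in Section~\ref{s:dual}.

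\begin{proposition}\label{p:compare}
Let $X$ and $X'$ have cutoffs in $[\e/2,\e]$, the same $\theta$ and $V$, no immigration and $\Lambda$-admissible data. Their selection strengths may differ. Suppose that their initial states satisfy $\|P_{\sqrt\e}(f-f')\|_\infty\le\e^{1/8}$. Then for every test functional of degree $k$ and size $\Lambda$,
\[
\E\Phi(X)-\E\Phi(X')=\cO(\e^{\gamma_k}).
\]
\end{proposition}

Summing along the cutoffs $\delta,\delta/2,\delta/4,\dots$ gives the following.

\begin{corollary}\label{c:transfer}
Let $V=0$. Suppose that $\theta$ and $f$ are $\Lambda$-admissible at cutoff $\delta$, and that $\Phi$ has degree $k$ and size $\Lambda$. Then for all $\e\le\delta$,
\[
|\E\Phi(X^\e)-\E\Phi(X^\delta)|\le C\Lambda^C\delta^{\gamma_k}.
\]
\end{corollary}

\section{Approximate duality - proof of Proposition~\ref{p:compare}}\label{s:dual}

\subsection{Competition between close relatives}

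For $\e\le\eta\le1/16$ define
\[
c_\e(\eta)=\frac1{2\pi}\log\frac\eta{\e^2}+c_0,\qquad
Q_t=P_\eta(\bX_t^2)-(P_\eta X_t)^2-c_\e(\eta)\,P_\eta X_t .
\]
By \eqref{thetaeps},
\begin{equation}\label{split}
\theta_\e=\theta+\frac1{2\pi}\log\frac1\eta+c_\e(\eta).
\end{equation}
Lemma~\ref{l:moments} gives $Q_t=\cO(1)$. The next lemma says that, on average, competition at distances below $\sqrt\eta$ is a linear term.

\begin{lemma}\label{l:Q}
Let $\tau=\sqrt\eta\le t\le T$, and suppose that there is no immigration in $(t-\tau,t]$. Then
\[
\E[Q_t\mid\F_{t-\tau}]=\cO(\eta^{1/4}).
\]
\end{lemma}

\begin{proof}
Write $\E'$ for the conditional expectation and put $Z=P_\tau X_{t-\tau}$. Let $\rho$ be either $K$ or $P_\eta$. By Lemma~\ref{l:kernel}, $\rho*T_\tau X_{t-\tau}=Z+\cO(\eta/\tau)$.

Apply \eqref{mild} with $\phi=\rho(x-\cdot)$ and compute the variation with \eqref{Gammaapprox}. By \eqref{mild} again, $\E'\bX_{t-r}=K*T_{\tau-r}X_{t-\tau}+\cO(\tau)$. We obtain
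\[
\E'[(\rho*X_t)^2]=Z^2+J_\rho+\cO(\eta^{1/2}),\qquad
J_\rho=2\int_0^\tau(K*\rho*T_r)^2*\big(K*T_{\tau-r}X_{t-\tau}\big)\,dr .
\]
The second derivatives of $Z^2$ are $\cO(1/\tau)$, so $P_\eta(Z^2)=Z^2+\cO(\eta^{1/2})$. Also $\E'P_\eta X_t=Z+\cO(\eta^{1/2})$. It therefore suffices to show that
\begin{equation}\label{Jdiff}
P_\eta J_K-J_{P_\eta}=c_\e(\eta)Z+\cO(\eta^{1/4}).
\end{equation}
Put $k_r=K*K*T_r$ and $\tilde k_r=K*P_\eta*T_r$. We split the integrals at $r_0=\eta^{3/4}\le\tau/2$.

For $r\ge r_0$, Lemma~\ref{l:kernel} shows that $k_r$ and $\tilde k_r$ are both within $C\eta r^{-3/2}$ of $P_r$ in $L^2$. Their squares are then within $C\eta r^{-2}$ of $P_r^2$ in $L^1$. Since also $\|P_\eta*(P_r^2)-P_r^2\|_1\le C\eta r^{-2}$, this range contributes $\cO(\eta/r_0)=\cO(\eta^{1/4})$ to the left side of \eqref{Jdiff}.

For $r\le r_0$ we have $\|K*T_{\tau-r}-P_\tau\|_1=\cO((r+\eta)/\tau)$. The function $k_r^2$ is even, $\|k_r\|_2^2\le C/(r+\e^2)$ and $\int|x|^2k_r^2\le C$. A second order Taylor expansion of $P_\tau$ gives
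\[
\big\|P_\eta*(k_r^2)*K*T_{\tau-r}-\|k_r\|_2^2\,P_\tau\big\|_1=\cO\Big(\frac{r+\eta}{(r+\e^2)\,\tau}\Big).
\]
The same bound holds with $\tilde k_r$ in place of $k_r$ and without the factor $P_\eta$. These errors integrate to $\cO(r_0/\tau)=\cO(\eta^{1/4})$. What remains is $Z$ multiplied by
\[
2\int_0^{r_0}\big(\|k_r\|_2^2-\|\tilde k_r\|_2^2\big)dr
=\frac1{2\pi}\log\frac{r_0}{\e^2}+c_0-\frac1{2\pi}\log\frac{r_0}\eta+O\Big(\frac\eta{r_0}+\frac{\e^2}\eta\Big),
\]
where we used \eqref{c0} and \eqref{tildek}. This proves \eqref{Jdiff}.
\end{proof}

\subsection{The duality}

Let $0=t_0<t_1<\dots<t_l=t\le T$ and $g_1,\dots,g_l\in\cD$. Let $X$ start from $f$, without immigration. Let $Y$ be an independent process which starts from $g_l$ and receives the immigration $g_j$ at time $t-t_j$, for each $j<l$. Assume that both have cutoffs in $[\e/2,\e]$, the same $\theta$ and $V$, and $\Lambda$-admissible data.

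For $r\in(t_{j-1},t_j)$ and $\sqrt\e\le\eta\le1/16$, set
\[
S_r=\sum_{i<j}X_{t_i}(g_i),\qquad H(r)=\E\exp\big(-S_r-\ip{X_r}{P_\eta Y_{t-r}}\big).
\]

\begin{lemma}\label{l:dual}
Uniformly in $r$,
\[
H(r)=\E\exp\Big(-\sum_{j=1}^lX_{t_j}(g_j)\Big)+\cO(\eta^{1/4}).
\]
\end{lemma}

\begin{proof}
As $r$ crosses $t_j$, the term $\ip{X_{t_j}}{P_\eta(g_j(1-Y/A))}$ in the exponent is exchanged for $X_{t_j}(g_j)$. So $H$ jumps by $\cO(\sqrt\eta)$. For the same reason, $H(t^-)$ is within $\cO(\sqrt\eta)$ of the expectation in the statement. It remains to bound the derivative of $H$ between these times.

Condition on $Y$ and put $\psi=P_\eta Y_{t-r}$. By Lemma~\ref{l:moments}, the derivatives of $\psi$ of order $n$ are $\cO(\eta^{-n/2})$ in $L^1$ and in $L^2$. A jump $J$ of $X(\psi)$ satisfies $|J|\le C\e\|\psi\|_2$ and $J\geq-X(\psi)$. Hence
\[
e^{-X(\psi)}\big|e^{-J}-1+J-\tfrac12J^2\big|\le C\e\|\psi\|_2\,J^2 .
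\]
Using \eqref{mp} and \eqref{Gammaapprox}, the generator of $X$ applied to $e^{-X(\psi)}$ is therefore
\[
e^{-X(\psi)}\Big\{-\ip X{\tfrac12\Delta\psi+\kappa\psi}+\ip{\bX^2}\psi+\ip X{\psi^2}\Big\}+\cO(\e^2\eta^{-2}+\e\eta^{-1/2}).
\]
The error is $\cO(\sqrt\eta)$. The same formula holds for $Y$, with test function $P_\eta X_r$.

The derivative of $H$ is the expectation of $e^{-S_r}$ times the difference of these two expressions. The Laplacians cancel. By \eqref{split}, so do the terms containing $\theta+\frac1{2\pi}\log\frac1\eta$. The terms containing $V$ cancel up to $\cO(\sqrt\eta)$, because $V$ is Lipschitz. The noise term of each process combines with the competition term of the other, and we are left with
\[
H'(r)=\E\Big[e^{-S_r-\ip{X_r}{P_\eta Y_{t-r}}}\big(\ip{Q^X_r}{Y_{t-r}}-\ip{Q^Y_{t-r}}{X_r}\big)\Big]+\cO(\sqrt\eta).
\]
Here $Q^X$ and $Q^Y$ are the fields $Q$ of the two processes, each with its own cutoff. In particular $H'(r)=\cO(1)$.

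Suppose that $r$ is at distance more than $\tau=\sqrt\eta$ from all the $t_j$. In the term containing $Q^X$, condition on $Y$ and use \eqref{freeze} to replace $X_r(\psi)$ in the exponent by $X_{r-\tau}(T_\tau\psi)$. This costs $\cO(\sqrt\tau)=\cO(\eta^{1/4})$. The exponential is now determined by $Y$ and by the path of $X$ up to time $r-\tau$. By Lemma~\ref{l:Q}, the term is $\cO(\eta^{1/4})$. The term containing $Q^Y$ is treated in the same way, conditioning on $X$.

Thus $H'(r)=\cO(\eta^{1/4})$ outside a set of times of length at most $(2l+2)\tau$, and the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{p:compare}]
Suppose first that $k=0$. By Lemma~\ref{l:moments}, we can cut off the $g_j$ outside a disc of radius $C\Lambda$ at a cost $\cO(\e)$. Apply Lemma~\ref{l:dual} to $X$ and to $X'$, with the same process $Y$ and with $\eta=\sqrt\e$. Letting $r\downarrow0$,
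\[
\E\Phi(X)-\E\Phi(X')=\E\, e^{-\ip{P_\eta f}{Y_t}}-\E\, e^{-\ip{P_\eta f'}{Y_t}}+\cO(\e^{1/8})=\cO(\e^{1/8}).
\]
For general $k$ we may assume that $\phi_i\ge0$. Replace each factor $X_{t_i}(\phi_i)$ by $\lambda^{-1}(1-e^{-\lambda X_{t_i}(\phi_i)})$, with $\lambda\le1$. By Lemma~\ref{l:moments}, this changes the expectation by $\cO(\lambda)$. The new functional is $\lambda^{-k}$ times a signed sum of $2^k$ functionals of degree zero. The total error is $\cO(\lambda+\lambda^{-k}\e^{1/8})$, and we take $\lambda=\e^{\gamma_k}$.
\end{proof}

\section{The scaling limit - proof of Theorem~\ref{t:main}}\label{s:limit}

In this section $V=0$, and $\theta$ and $f$ are fixed. At cutoff $\delta$ the data are admissible with $\Lambda=C\log(1/\delta)$, so $\cO(\cdot)$ hides only powers of $\log(1/\delta)$.

By Corollary~\ref{c:transfer}, $\E\Phi(X^\e)$ converges for every test functional. The limit does not depend on $s$, by Proposition~\ref{p:compare}. Taking $\delta$ fixed in the corollary shows that all moments of $X^\e_t(1)$ are bounded uniformly in $\e$ and $t\le T$.

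\subsection{Tightness}

Let $\phi$ range over a bounded subset of $C_b^2(\R^2)$. At cutoff $\delta$, \eqref{mp}, \eqref{Gammabound} and Burkholder's inequality give, for $\delta^2\le h\le1$,
\begin{equation}\label{incr}
\sup_{t\le r\le t+h}|X^\delta_r(\phi)-X^\delta_t(\phi)|=\cO(\sqrt h).
\end{equation}
For small $h\ge\e^2$, apply Corollary~\ref{c:transfer} with $k=4$ and $\delta=\e\vee h^{81}$. (No transfer is needed if $\delta=\e$.) Since $\log(1/\delta)\le 81\log(1/h)$, we find
\[
\E\big[(X^\e_{t+h}(\phi)-X^\e_t(\phi))^4\big]\le Ch^{3/2}.
\]
By Kolmogorov's criterion, the linear interpolations of $X^\e(\phi)$ on a time grid of mesh $\e^2$ are tight in $C([0,T],\R)$. Their H\"older norms of order $1/10$ are bounded in $L^4$, uniformly in $\phi$. By \eqref{incr} with $\delta=\e$ and a union bound, $X^\e(\phi)$ is uniformly close to its interpolation with probability tending to one.

Let $\phi_n$ be smooth functions with values in $[0,1]$, bounded in $C_b^2$, which vanish on $B(0,n)$ and equal one outside $B(0,n+1)$. By Corollary~\ref{c:transfer} and Lemma~\ref{l:moments},
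\[
\lim_{n\to\infty}\limsup_{\e\to0}\E X^\e_t(\phi_n)\le C\delta^{1/20}
\]
for every small $\delta$, so this limit is zero. With the equicontinuity above, $\sup_{t\le T}X_t^\e(\phi_n)$ is small in probability for large $n$ and small $\e$.

By the standard criterion \cite[Theorem II.4.1]{Per02}, $X^\e$ is tight as $\e\to0$, with continuous limit points. The Laplace functionals converge, so there is only one limit point $X$. By uniform integrability, Corollary~\ref{c:transfer} also holds with $X$ in place of $X^\e$.

\subsection{The martingale problem}

Fix $\phi\in C_c^\infty$. Let $N^\eta$ be the functional in Theorem~\ref{t:main}, and let $M^\eta$ be the right side of \eqref{limitmp} with $N^\eta$ in place of $N$. We first evaluate these functionals on $X^\delta$, where $\delta=\eta^n$ and $n$ is a large constant.

Comparing with \eqref{mp} and using \eqref{split},
\[
\mathcal M_t(\phi)=M^\eta_t+\int_0^t\ip{Q_r}\phi\,dr+\cO(\eta).
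\]
By Lemma~\ref{l:Q}, $\E[\ip{Q_r}\phi\ip{Q_{r'}}\phi]=\cO(\eta^{1/4})$ when $|r-r'|\ge\sqrt\eta$. For other $r,r'$ it is $\cO(1)$. Therefore
\begin{equation}\label{Mclose}
\E\big[(M_t^\eta-\mathcal M_t(\phi))^2\big]=\cO(\eta^{1/4}),
\end{equation}
and the same holds with $\eta$ replaced by any $\eta'\in[\eta/2,\eta]$. Moreover $\mathcal M(\phi)$ is a martingale, and $\Gamma(\phi)=2X^\delta(\phi^2)+\cO(\delta)$.

Let $r\le t$, and let $Z$ be a test functional of degree zero whose times are at most $r$. For $X^\delta$ we obtain, with constants independent of $\eta$,
\begin{align}
&\E\big[(N_t^\eta-N_t^{\eta'})^2\big]\le C\eta^{1/5},\qquad \E\big[(N^\eta_t-N^\eta_r)^2\big]\le C(t-r)^2\log^C(1/\eta)+\eta,\label{Nest}\\
&\big|\E[Z(M_t^\eta-M_r^\eta)]\big|+\Big|\E\Big[Z\Big((M^\eta_t-M^\eta_r)^2-2\int_r^tX_v(\phi^2)\,dv\Big)\Big]\Big|\le C\eta^{1/10}.\label{Mest}
\end{align}
The random variables inside these expectations are integrals of test functionals of degree at most four and size at most $C\eta^{-3/2}$. If $n$ is large enough, the error in Corollary~\ref{c:transfer} is $O(\eta^2)$. So \eqref{Nest} and \eqref{Mest} hold for $X$ as well, with different constants.

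By the first bound in \eqref{Nest}, $N^\eta_t$ converges in $L^2$, at rate $\eta^{1/10}$. Choosing $\eta$ to be a high power of $t-r$ in the second bound gives $\E[(N_t-N_r)^2]\le C(t-r)^{3/2}$. So $N$ has a continuous version. Finally let $\eta\to0$ in \eqref{Mest}. The functionals $Z$ span a dense subspace of $L^2(\F_r)$, and (i) follows.

\subsection{Duality and the Markov property}

Let $g\in\cD$, $0\le r<t$, and let $Z$ be as above. Let $Y$ be an independent copy of the limit, started from $g$. We claim that
\begin{equation}\label{markov}
\E\big[Ze^{-X_t(g)}\big]=\lim_{\eta\to0}\E\big[Z\,\Psi_\eta(X_r)\big],\qquad\text{where }\ \Psi_\eta(m)=\E\, e^{-\ip m{P_\eta Y_{t-r}}} .
\end{equation}
We may assume that the functions defining $Z$ are in $\cD$. For two processes with cutoff $\delta=\eta^n$, Lemma~\ref{l:dual} shows that the two expectations differ by $\cO(\eta^{1/4})$.

The left side transfers to the limit by Corollary~\ref{c:transfer}. On the right side, condition on $Y^\delta$. Outside an event of probability $O(\eta)$ we have $Y^\delta_{t-r}(1)\le1/\eta$, and then we are looking at a test functional of $X^\delta$ of size $C\eta^{-5/2}$. For large $n$ we can thus replace $X^\delta$ by $X$. Conditioning on $X$, we replace $Y^\delta$ by $Y$ in the same way. This proves \eqref{markov}.

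The case $r=0$ is the self-duality. For $r>0$, \eqref{markov} says that the bounded variables $\Psi_\eta(X_r)$ converge weakly in $L^2(\F_r)$ to $\E[e^{-X_t(g)}\mid\F_r]$. This conditional expectation is therefore a function of $X_r$, which is the Markov property. The proof of Theorem~\ref{t:main} is complete.

\begin{remark}
The competition does not disappear in the limit. In the proof of Lemma~\ref{l:moments}, the mean $m$ of $U^0$ at cutoff $\delta$ satisfies $m'\le C\log(1/\delta)\,m-cm^2$, whatever the initial state. Take $\delta$ to be a large negative power of $n$ in Corollary~\ref{c:transfer}. This shows that the limit started from $nf$ has $\E X_1(\varrho)\le C\log n$. For a super-Brownian motion this mean would be linear in $n$.
\end{remark}

\section{The phase transition - proof of Theorems~\ref{t:phase} and~\ref{t:threshold}}\label{s:phase}

We show extinction for one value of $\theta$ and survival for another, both uniformly in $\e$. In each case we verify a finite time criterion at a fixed cutoff $\delta$ and transfer it to all $\e\le\delta$.

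\subsection{Extinction}\label{s:ext}

Let $V=0$ and $\theta\le0$. Let $n_t$ be the number of lineages at rescaled time $t$ in the dual process started from a single lineage, and put $\chi_\e(t)=\E n_t$.

Each lineage is marked at rate $2\e^{-2}$, and each pair is marked together at a bounded rate. An event with $j\ge1$ marks changes $n_t$ by $\nu-j$. This has mean at most $j(\beta-1)$ and square at most $4j^2$. Hence
\[
\frac d{dt}\E n_t\le\theta_\e\,\E n_t,\qquad \frac d{dt}\E n_t^2\le(2\theta_\e+C)\,\E n_t^2+C\e^{-2}\,\E n_t .
\]
Since $\theta_\e\le\frac1\pi\log\frac1\e+c_0$, for $t\le1$ we get
\[
\chi_\e(t)\le e^{\theta_\e t},\qquad \E n_t^2\le C\e^{-2-t}.
\]
Apply the Bonferroni inequalities in \eqref{momdual} and integrate over the starting point. For any integrable initial state $f\neq0$,
\begin{equation}\label{chi}
0\le\chi_\e(t)-\frac{\E X^\e_t(1)}{\ip f1}\le\frac{\|f\|_\infty}A\,\E n_t^2\le C\|f\|_\infty\,\e^{-t}.
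\end{equation}

Let $t\le t_*=1/64$, $\e'\in[\e/2,\e]$ and $|\theta|\le\log^2(1/\e)$. Take $f=\e^{1/32}\phi$ with a fixed non-zero $\phi\in\cD$. Then \eqref{chi} and Proposition~\ref{p:compare} with $k=1$ give
\[
|\chi_\e(t)-\chi_{\e'}(t)|\le C\big(\e^{1/16-1/32}\log^C(1/\e)+\e^{1/32-1/64}\big)\le C\e^{1/64}.
\]
Now fix a small $\delta$ and let $\theta=\theta_-:=-\log^2(1/\delta)$. Summing over scales, $\chi_\e(t)\le e^{\theta_\delta t}+C\delta^{1/64}$ for all $\e\le\delta$. If $\delta$ is small enough, $\chi_\e(t_*)\le1/2$, and $\chi_\e(t)\le2$ for $t\le t_*$.

By the Markov property and the first inequality in \eqref{chi},
\begin{equation}\label{decay}
\E X^\e_t(1)\le 4\cdot2^{-t/t_*}\ip f1\qquad(\e\le\delta,\ \theta=\theta_-).
\end{equation}
If instead $q_0\equiv1$, then \eqref{momdual} and translation invariance show that $\E q(0)$ is at least halved in each rescaled time interval of length $t_*$. So it tends to zero.

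\subsection{Survival}

We use a block construction. Two points need care. The blocks must be independent at a distance which does not depend on $\e$. Also, the state at the end of a block is rough, and we must be able to start again from it.

\paragraph*{Seeds and blocks}
For $k\le2$ and $T\le1$, the error in Proposition~\ref{p:compare} is at most $C\Lambda^{C_*}\e^{1/24}$ for some $C_*$. Fix $a\le10^{-3}$ with $11aC_*\le1/100$ and $1/a$ an integer. Let $\delta$ be a small power of $2^{-1/a}$, and put
\[
\theta=\Theta=\delta^{-4a},\qquad\ell=m=\Theta^{-1/2},\qquad T=C_1/\Theta .
\]
The constants $C_1$ and $L\geq3$ will be chosen below, independently of $\delta$. Consider the dyadic squares $S_i=\ell((i,0)+[0,1)^2)$, $i\in\mathbb Z$.

For $\e\le\delta$, a \emph{seed} in $S_i$ is a function $f$ supported in $S_i$ such that
\begin{itemize}
\item $0\le f\le\e^{-3a}$ and $\int f=m$;
\item the average of $f$ over any dyadic square of side $\sigma\in[\e,\delta]$ is at most $\sigma^{-3a}$.
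\end{itemize}
For example, $\Theta^{1/2}\mathbf 1_{S_i}$ is a seed.

We confine the process with the potential $V(z)=\Theta\,v(|z|/\ell-L)$, where $v(r)=((1-r)^{-4}-1)_+$ for $r<1$ and $v(r)=\infty$ for $r\ge1$. Then $\beta=0$ outside $B(0,(L+1)\ell)$. Started from a seed in $S_0$, the confined process depends only on the events centred in $B(0,(L+2)\ell)$. It lies below the process without potential.

\begin{lemma}\label{l:block}
There are $C_1$ and $L$ such that the following holds with probability tending to one as $\delta\to0$, uniformly in $\e\le\delta$ and in the seed $f$ in $S_0$. The confined process started from $f$ lies, at time $T$, above a seed in $S_1$ and above a seed in $S_{-1}$.
\end{lemma}

\begin{proof}
For dyadic $\rho\in[\e,\delta]$, let $f^\rho$ be obtained by averaging $f$ over the dyadic squares of side $\rho$. Let $X^{(\rho)}$ be the confined process with cutoff $\rho$ started from $f^\rho$. Let $X=X^{(\e)}$ be the one with cutoff $\e$ started from $f$. (If $\e$ is dyadic, we use this second meaning.)

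\emph{Step 1: transfer.} We claim that if $\phi$ is bounded by $\rho^{-11a}$ and $\rho^{-11a}$-Lipschitz, then
\begin{equation}\label{blocktransfer}
\big|\E[X_T(\phi)^j]-\E[X^{(\rho)}_T(\phi)^j]\big|\le C\rho^{1/40},\qquad j=1,2 .
\end{equation}
It is enough to compare two consecutive cutoffs, both in $[\rho/2,\rho]$. Their initial states are bounded by $C\rho^{-3a}$ and have the same averages on squares of side $\rho$. So they satisfy the hypothesis of Proposition~\ref{p:compare}. Put $M=\rho^{-8a}$. The potential $V\wedge M$ is $C\rho^{-11a}$-Lipschitz. With this potential, the proposition applies with $\Lambda=C\rho^{-11a}$ and gives the error $C\rho^{1/40}$.

The processes with potentials $V$ and $V\wedge M$ agree unless the latter has an event with $k=1$ centred in $\{V>M\}$. The expected number of such events is at most
\[
C\rho^{-4}\int_0^T\!\!\int_{\{V>M\}}\E\bX_t(z)\,dz\,dt .
\]
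Drop the competition term. The mean is then bounded by that of a random walk started in $S_0$, with mass growing at rate at most $\Theta+C\log(1/\rho)$, and killed at rate at least $cM$ in $\{V\ge M/20\}$.

The annulus $\{M/20\le V\le M\}$ has width $h$ of order $\ell(\Theta/M)^{1/4}$. To cross it, the walk must either survive there for a time $h/\sqrt M$, or move a distance $h/2$ within such a time. The probability of this is at most $C\rho^{-C}e^{-ch\sqrt M}$, and $h\sqrt M\geq c\rho^{-a}$. So the two processes agree outside an event whose probability is smaller than any power of $\rho$. By Lemma~\ref{l:moments} and the Cauchy-Schwarz inequality, \eqref{blocktransfer} follows.

\emph{Step 2: growth.} Let $\phi\le\mathbf 1_{S_1}$ be non-negative, $C/\ell$-Lipschitz and equal to one on the concentric square of side $\ell/2$. Write \eqref{mp} at cutoff $\delta$ in mild form, for the linear operator which includes $\kappa$:
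\[
X^{(\delta)}_T(\phi)=I-I'+\mathcal M .
\]
Here $I$ is deterministic, $I'\ge0$ comes from the competition, and $\mathcal M$ is the martingale term.

We have $\theta_\delta T\to C_1$ as $\delta\to0$, so $I\le Cm$. Brownian motion started in $S_0$ is in the smaller square at time $T=C_1\ell^2$ with probability at least $c/C_1$. For large $L$ this remains true if it is killed on leaving $B(0,(L-1)\ell)$. Since $\delta/\ell\to0$, Donsker's theorem gives $I\ge c\,m\,e^{C_1}/C_1$ for small $\delta$. Choose $C_1$, and then $L$, so that $I\geq4m$.

Up to time $T$ the mean mass is at most $Cm$, and the mean density is at most $C\delta^{-3a}=C\Theta^{3/4}$. By \eqref{Gammabound},
\[
\E\mathcal M^2\le CmT=o(m^2),\qquad \int\E\big[\bX_t^{(\delta)}(x)^2\big]dx\le Cm\big(\Theta^{3/4}+\log(1/\delta)\big).
\]
The second bound gives $\E I'\le CTm\Theta^{3/4}=o(m)$. As $0\le X_T^{(\delta)}(\phi)\le I+\mathcal M$, this variable has mean $I-o(m)$ and variance $o(m^2)$.

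Since $\delta^{1/40}=o(m^2)$, \eqref{blocktransfer} shows that the same is true of $X_T(\phi)$. Thus $X_T(S_1)\ge2m$ with probability tending to one.

\emph{Step 3: regularity.} Let $\rho$ be one of our cutoffs and let $\phi$ be a probability measure. Drop both the competition and the potential. Over $[0,T]$ the mass then grows by a factor at most $C\rho^{-T}$. By \eqref{tr}, the mean density is at most $C\rho^{-T}m/T$ on $[T/2,T]$. The atom of $T_r$ is negligible for $r\ge T/2$.

Estimate the variation by \eqref{Gammabound}, using the bound on the mass on $[0,T/2]$ and the bound on the density on $[T/2,T]$. This gives
\begin{equation}\label{second}
\E\big[X_T^{(\rho)}(\phi)^2\big]\le C\rho^{-3T}\big((m/T)^2+(m/T)\log(1/\rho)\big)\le C\rho^{-3T}\,\Theta\log(1/\rho).
\end{equation}
Let $D$ be a dyadic square of side $\sigma\in[\e,\delta]$. The function $\mathbf 1_D/|D|$ lies below a $C\sigma^{-3}$-Lipschitz function of integral at most $9$. Take $\rho=\e\vee\sigma^n$, with $n$ a fixed integer larger than $1/a$. If $\rho>\e$, use \eqref{blocktransfer}. Since $T\to0$ with $\delta$, \eqref{second} yields, for small $\delta$,
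\[
\E\big[(X_T(D)/|D|)^2\big]\le C\sigma^{-a/2}\Theta,\qquad\E[X_T(x)^2]\le C\e^{-a/2}\Theta .
\]
Remove from $S_1$ all the points where $X_T>\e^{-3a}$. Remove also all dyadic squares of side $\sigma\in[\e,\delta]$ on which the average of $X_T$ exceeds $\sigma^{-3a}$. The expected mass removed is at most
\[
C\ell^2\Theta\Big(\e^{5a/2}+\sum_{\sigma}\sigma^{5a/2}\Big)\le C\delta^{5a/2}=o(m).
\]
With probability tending to one, what remains in $S_1$ has mass at least $m$. Multiplying it by a constant at most one gives a seed. The square $S_{-1}$ is treated in the same way.
\end{proof}

Call $(i,n)$ \emph{occupied} if $X^\e_{nT}$, the process without potential, lies above a seed in $S_i$. Apply Lemma~\ref{l:block} to that seed, with the potential centred at $(\ell i,0)$. Given the past, both $(i\pm1,n+1)$ are occupied on an event whose probability is as close to one as we wish. These events are conditionally independent for values of $i$ more than $2L+4$ apart.

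We can therefore compare with finite range dependent oriented percolation of density close to one \cite[Section 4]{Dur95}. Fix $\delta$ small enough and write $\theta_+=\Theta$. For $\theta=\theta_+$ and all $\e\le\delta$, the comparison gives two conclusions.
\begin{enumerate}
\item[(a)] If $X^\e_0\ge\Theta^{1/2}\mathbf 1_{S_0}$, then with probability at least $1/2$ every level $n$ has an occupied site. In particular $X^\e_{nT}(1)\ge m$ for all $n$.
\item[(b)] If $q_0\equiv1$, then $(0,2n)$ is occupied with probability at least $1/2$, for every $n$. Hence $\E q_t(0)$ does not tend to zero.
\end{enumerate}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{t:phase}]
The law of $X^\e$ is stochastically increasing in $\theta$, and so is that of $X$. The values of $\theta$ for which $X_t(1)\to0$ in probability for every $f$ therefore form a half-line, possibly empty or equal to $\R$. Let $\theta_c$ be its endpoint.

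Letting $\e\to0$ in \eqref{decay} gives exponential decay for $\theta\le\theta_-$. For $\theta\ge\theta_+$, take $f\in\cD$ above $\Theta^{1/2}\mathbf 1_{S_0}$. The event that $X_{nT}(1)\ge m$ for $n=1,\dots,n_0$ is closed, so by (a) it has probability at least $1/2$ for the limit. Letting $n_0\to\infty$ proves the last statement of the theorem. It also shows that $\theta_-\le\theta_c\le\theta_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:threshold}]
By Subsection~\ref{s:ext} and (b), for small $u$ the value of $\theta$ which corresponds to $\mu_c$ in \eqref{thetaeps} lies in $[\theta_-,\theta_+]$. Since $\e^2=2\pi bu$,
\[
(1-\mu_c)(1+s)=1+\pi bu\Big(\frac1{2\pi}\log\frac1u+O(1)\Big).
\]
Substituting $b=s/(1+s)$ gives the result.
\end{proof}

\appendix
\section{A kernel estimate}

The measure $T_r$ is the law at time $r$ of a random walk which jumps at rate $2\e^{-2}$ with density $K*K$. Write $T_r=e^{-2r/\e^2}\delta_0+p_r(x)\,dx$.

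\begin{lemma}\label{l:kernel}
For $r\geq0$,
\begin{equation}\label{tr}
p_r(x)\le \frac C{r+\e^2}\exp\Big(-\frac{|x|}{\sqrt{r+\e^2}}\Big).
\end{equation}
Let $k=K^{*j}*P_\eta*T_r$ with $j\in\{0,1,2\}$ and $\eta\ge0$, where either $j\ge1$ or $\eta\ge\e^2$. With $v=\eta+r+\e^2$,
\[
k(x)\le\frac Cv\,e^{-|x|/(C\sqrt v)},\qquad\|k-P_v\|_2\le\frac{C\e^2}{v^{3/2}},\qquad\|k-P_v\|_1\le\frac{C\e^2}v\log\frac{2v}{\e^2}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $\e=1$. The Fourier transform $\hat K$ is real and square integrable, and
\[
\hat K(\xi)^2=1-\tfrac14|\xi|^2+O(|\xi|^4),\qquad 1-\hat K(\xi)^2\ge c\,(|\xi|^2\wedge1).
\]
The transform of $p_r$ is $e^{-2r}(e^{2r\hat K^2}-1)$, whose integral is at most $C/(1+r)$.

Multiply $p_r$ by $e^{\zeta\cdot x}$, where $|\zeta|=(1+r)^{-1/2}$. This tilts the jump density, and changes its total mass by $O(|\zeta|^2)$. The normalised tilted densities satisfy the same bounds on the modulus of their Fourier transforms, uniformly in $\zeta$. So $e^{\zeta\cdot x}p_r(x)\le C/(1+r)$, which gives \eqref{tr}. The pointwise bound on $k$ follows by convolution.

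For $|\xi|\le1$, the transforms of $k$ and $P_v$ differ by at most $C(|\xi|^2+v|\xi|^4)e^{-cv|\xi|^2}$. On $\{|\xi|>1\}$ both have $L^2$ norm at most $Ce^{-cv}$. Plancherel's theorem gives the $L^2$ bound. For the $L^1$ bound, use the Cauchy-Schwarz inequality on a disc of radius $C\sqrt v\log(2v)$, and the pointwise bound outside it.
\end{proof}

Since $\|P_v\|_2^2=1/(4\pi v)$, the lemma gives $\|k\|_2^2=1/(4\pi v)+O(\e^2v^{-2})$. Hence there is a constant $c_0$ such that, for $t\ge\e^2$,
\begin{equation}\label{c0}
2\int_0^t\|K*K*T_r\|_2^2\,dr=\frac1{2\pi}\log\frac t{\e^2}+c_0+O\Big(\frac{\e^2}t\Big).
\end{equation}
By scaling, $c_0$ does not depend on $\e$. Similarly, for $\e^2\le\eta\le t$,
\begin{equation}\label{tildek}
2\int_0^t\|K*P_\eta*T_r\|_2^2\,dr=\frac1{2\pi}\log\frac t\eta+O\Big(\frac\eta t+\frac{\e^2}\eta\Big).
\end{equation}

\begin{thebibliography}{EFHP26}

\bibitem[BDS89]{BDS89} M.~Bramson, R.~Durrett and G.~Swindle. Statistical mechanics of crabgrass. \emph{Ann. Probab.}, 17, 1989.

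\bibitem[BEV10]{BEV10} N.~H. Barton, A.~M. Etheridge and A.~V\'eber. A new model for evolution in a spatial continuum. \emph{Electron. J. Probab.}, 15, 2010.

\bibitem[BMS24]{BMS24} C.~Barnes, L.~Mytnik and Z.~Sun. Wright-Fisher stochastic heat equations with irregular drifts. arXiv:2402.11160, 2024.

\bibitem[CE18]{CE18} J.~A. Chetwynd-Diggle and A.~M. Etheridge. SuperBrownian motion and the spatial Lambda-Fleming-Viot process. \emph{Electron. J. Probab.}, 23, 2018.

\bibitem[CP20]{CP20} J.~T. Cox and E.~A. Perkins. Rescaling the spatial Lambda-Fleming-Viot process and convergence to super-Brownian motion. \emph{Electron. J. Probab.}, 25, 2020.

\bibitem[CS80]{CS80} J.~L. Cardy and R.~L. Sugar. Directed percolation and Reggeon field theory. \emph{J. Phys. A}, 13, 1980.

\bibitem[DP99]{DP99} R.~Durrett and E.~A. Perkins. Rescaled contact processes converge to super-Brownian motion in two or more dimensions. \emph{Probab. Theory Related Fields}, 114, 1999.

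\bibitem[Dur95]{Dur95} R.~Durrett. Ten lectures on particle systems. In \emph{Lecture Notes in Math.} 1608. Springer, 1995.

\bibitem[EFHP26]{EFHP26} A.~Etheridge, R.~Forien, T.~Hughes and S.~Penington. Fluctuations for fully pushed stochastic fronts. arXiv:2604.00128, 2026.

\bibitem[EP94]{EP94} S.~N. Evans and E.~A. Perkins. Measure-valued branching diffusions with singular interactions. \emph{Canad. J. Math.}, 46, 1994.

\bibitem[Eth08]{Eth08} A.~M. Etheridge. Drift, draft and structure: some mathematical models of evolution. \emph{Banach Center Publ.}, 80, 2008.

\bibitem[EVY20]{EVY20} A.~M. Etheridge, A.~V\'eber and F.~Yu. Rescaling limits of the spatial Lambda-Fleming-Viot process with selection. \emph{Electron. J. Probab.}, 25, 2020.

\bibitem[FP17]{FP17} R.~Forien and S.~Penington. A central limit theorem for the spatial $\Lambda$-Fleming-Viot process with selection. \emph{Electron. J. Probab.}, 22, 2017.

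\bibitem[HT04]{HT04} P.~Horridge and R.~Tribe. On stationary distributions for the KPP equation with branching noise. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 40, 2004.

\bibitem[Jan81]{Jan81} H.~K. Janssen. On the nonequilibrium phase transition in reaction-diffusion systems with an absorbing stationary state. \emph{Z. Phys. B}, 42, 1981.

\bibitem[KT26]{KT26} J.~Koskela and O.~Tough. Well-posedness for Wright-Fisher SPDEs with measurable drift. arXiv:2609.23518, 2026.

\bibitem[LKN13]{LKN13} M.~O. Lavrentovich, K.~S. Korolev and D.~R. Nelson. Radial Domany-Kinzel models with mutation and selection. \emph{Phys. Rev. E}, 87, 2013.

\bibitem[LPZ14]{LPZ14} S.~P. Lalley, E.~A. Perkins and X.~Zheng. A phase transition for measure-valued SIR epidemic processes. \emph{Ann. Probab.}, 42, 2014.

\bibitem[MT94]{MT94} C.~Mueller and R.~Tribe. A phase transition for a stochastic PDE related to the contact process. \emph{Probab. Theory Related Fields}, 100, 1994.

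\bibitem[MT95]{MT95} C.~Mueller and R.~Tribe. Stochastic p.d.e.'s arising from the long range contact and long range voter processes. \emph{Probab. Theory Related Fields}, 102, 1995.

\bibitem[MW17]{MW17} J.-C. Mourrat and H.~Weber. Convergence of the two-dimensional dynamic Ising-Kac model to $\Phi^4_2$. \emph{Comm. Pure Appl. Math.}, 70, 2017.

\bibitem[Myt98]{Myt98} L.~Mytnik. Weak uniqueness for the heat equation with noise. \emph{Ann. Probab.}, 26, 1998.

\bibitem[Myt99]{Myt99} L.~Mytnik. Uniqueness for a competing species model. \emph{Canad. J. Math.}, 51, 1999.

\bibitem[Nel66]{Nel66} E.~Nelson. A quartic interaction in two dimensions. In \emph{Mathematical Theory of Elementary Particles}. MIT Press, 1966.

\bibitem[Per02]{Per02} E.~A. Perkins. Dawson-Watanabe superprocesses and measure-valued diffusions. In \emph{Lecture Notes in Math.} 1781. Springer, 2002.

\bibitem[Ros92]{Ros92} J.~Rosen. Renormalization and limit theorems for self-intersections of superprocesses. \emph{Ann. Probab.}, 20, 1992.

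\end{thebibliography}

\end{document}
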